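\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\vt}{\vartheta}

\title{Crystallization of ground states for a nonlinear Schr\"odinger system with attractive and repulsive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gross--Pitaevskii system for $N$ condensates in $\R^2$, with attraction $a$ inside each component and repulsion $\beta$ between components. For every $\beta>0$ we prove that its ground states crystallize once $a$ is close enough to the collapse threshold $a^*$. Among all periodic configurations of a given density, with any period lattice and any number of components per cell, the energy per component is minimized only by a triangular lattice of translates of a single profile. The result is exact, and the admissible range of $a$ does not depend on $N$. A quantitative version determines the leading term of the energy, as $N\to\infty$, in bounded domains and in traps. It also shows that almost every component of a ground state lies in a patch of the crystal.
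\end{abstract}

\section{Introduction}

This paper deals with ground states of the system
\begin{equation}\label{sys}
-\Delta u_i+V(x)u_i=\mu_iu_i+au_i^3-\beta\sum_{j\ne i}u_j^2u_i\ \ \text{in }\R^2,\qquad \int u_i^2=1,\quad i=1,\dots,N.
\end{equation}
It describes a mixture of $N$ Bose--Einstein condensates in a trap $V$. The intraspecies interaction is attractive ($a>0$) and the interspecies interaction is repulsive ($\beta>0$). Ground states are the minimizers of $E(u)+\sum_i\int Vu_i^2$ under the mass constraints, where
\begin{equation}\label{energy}
E(u):=\sum_iE_i,\quad E_i:=\E_a(u_i)+\frac\beta2\sum_{j\ne i}\int u_i^2u_j^2,\quad \E_a(w):=\int|\nabla w|^2-\frac a2\int w^4 .
\end{equation}
Taking absolute values does not increase the energy, so all components are assumed nonnegative.

Let $Q$ be the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ in $\R^2$ (see \cite{K}). Set
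\[
a^*:=\|Q\|_2^2,\qquad q:=Q/\|Q\|_2,\qquad \delta:=1-a/a^* .
\]
Then $\|\nabla q\|_2=1$. The sharp Gagliardo--Nirenberg inequality \cite{W1} says that $\E_{a^*}(w)\ge0$ for $\|w\|_2\le1$, and hence
\begin{equation}\label{GN}
\E_a(w)=\delta\|\nabla w\|_2^2+(1-\delta)\E_{a^*}(w)\ge\delta\|\nabla w\|_2^2\qquad\text{if }\|w\|_2\le1,\ 0<a<a^*.
\end{equation}

For $N=1$, Guo and Seiringer \cite{GS} proved that ground states shrink to a spike of shape $q$ as $a\nearrow a^*$. Guo, Zeng and Zhou \cite{GZZ} treated $N=2$. They showed that in a common trap $|x|^p$ the two components become two such spikes, whose distance is much larger than their widths. We refer to \cite{GLWZ,YT} for attractive coupling and to \cite{LW} for semiclassical spikes. These works concern one or two components. The basic question for a repulsive mixture is which pattern the components form when there are many of them. For strong repulsion it was explored numerically in \cite{CLLL}. In the limiting case $a=0$, $\beta=\infty$, Caffarelli and Lin \cite{CL} conjectured that the pattern is hexagonal. We answer the question for every finite $\beta>0$ and all $a$ in an interval $(a_0(\beta),a^*)$.

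We begin with $V=0$ and the periodic setting that is customary for crystallization problems \cite{BL}. Let $\Gamma$ be a lattice in $\R^2$, or $\Gamma=\{0\}$. A \emph{configuration} is a family $(u_i)$ consisting of $N$ nonnegative functions in $H^1(\R^2)$ of unit $L^2$ norm, together with their translates by $\Gamma$. Each translate counts as a separate component. In \eqref{energy}, $i$ now runs over one representative of each $\Gamma$-orbit, and $j$ runs over all components. Cardinalities and areas of $\Gamma$-invariant sets are always taken modulo $\Gamma$.

We identify $\R^2$ with $\mathbb C$ and write $\omega=e^{\ii\pi/3}$ and $\Lambda=\mathbb Z+\omega\mathbb Z$. A similarity $g(z)=p+mz$ acts on functions by $w^g:=|m|^{-1}w\circ g^{-1}$. This action preserves masses and multiplies $E$ by $|m|^{-2}$. Given a function $U$ and a number $D>0$, put $U_v:=U(\cdot-Dv)$. The families $(U_v^g)_{v\in\Lambda}$ are called \emph{crystals}, and their density is that of the point set $g(D\Lambda)$.

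\begin{thm}\label{thm1}
For every $\beta>0$ there is $a_0=a_0(\beta)\in(0,a^*)$ such that, for each $a\in(a_0,a^*)$, there exist $D,\kappa>0$ and a smooth, exponentially decaying function $U>0$, with $U(\omega x)=U(x)$, for which the following holds. For every lattice $\Gamma$, every $N\ge1$ and every configuration,
\begin{equation}\label{main}
\frac{E(u)}N\ge\kappa\rho,\qquad\text{where }\rho:=\frac N{|\R^2/\Gamma|}.
\end{equation}
Equality holds if and only if the configuration is, up to relabeling, a crystal. Moreover, as $a\nearrow a^*$ we have $U\to q$ in $H^1(\R^2)$ and
\begin{equation}\label{asym}
2D=\ln\frac1\delta+\frac12\ln\ln\frac1\delta+O(1),\qquad \kappa=\frac{\sqrt3}2\,\delta D^2\big(1+O(D^{-1})\big).
\end{equation}
\end{thm}

In particular, if $\Gamma$ is a sublattice of index $N$ in $\Lambda$, every ground state is an exact triangular lattice of identical spikes, however large $N$ is. The number $D$ is the ratio of the lattice spacing to the width of a spike.

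\begin{rem}
Some restriction on $a$ is necessary. With $n=\sum_ju_j^2$, one has
\[
E(u)=\sum_i\E_{a+\beta}(u_i)+\frac\beta2\int_{\R^2/\Gamma}n^2 .
\]
If $a+\beta<a^*$, this gives $E(u)/N>\beta\rho/2$. The bound is approached by letting all components spread out, so the mixture is miscible and has no periodic ground state. We do not determine the optimal $a_0(\beta)$, and our results do not cover the case $a=0$, $\beta=\infty$ of \cite{CL}.
\end{rem}

Theorem \ref{thm1} has a quantitative form. Let $R\ge0$ and $0<\eta\le\frac12$. We call $u_i$ \emph{$(R,\eta)$-crystalline at density $\rho$} if there are a crystal $(U_v^g)$ of density $\rho$ and distinct indices $j(v)$, for $v\in\Lambda$ with $|v|\le R$, such that
\[
j(0)=i\qquad\text{and}\qquad\|u_{j(v)}-U_v^g\|_2<\eta\ \ \text{for all these }v .
\]

\begin{thm}\label{thm2}
Let $a_0<a<a^*$ and $\rho>0$, and let $\Gamma$ be a lattice or $\{0\}$. Let $\Sigma$ be a $\Gamma$-invariant measurable set containing the $2\rho^{-1/2}$-neighborhood of the support of every component. Then
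\begin{equation}\label{stab}
\G:=E(u)+\kappa\rho^2|\Sigma|-2\kappa\rho N\ \ge\ c\rho\,N_{R,\eta},
\end{equation}
where $N_{R,\eta}$ is the number of components that are not $(R,\eta)$-crystalline at density $\rho$. The constant $c>0$ depends only on $a,\beta,R,\eta$.
\end{thm}

With this estimate we return to finitely many confined components, so that $\Gamma=\{0\}$. Minimizers then exist for $a<a^*$, by \eqref{GN} and compact embedding, as in \cite{GZZ}.

\begin{thm}\label{thm3}
Let $a_0<a<a^*$, fix $R$ and $\eta$, and let $N\to\infty$.
\begin{itemize}
\item[\rm(i)] Let $\Omega$ be a bounded Lipschitz domain, and let $u$ minimize $E$ over $u_i\in H_0^1(\Omega)$. Then $E(u)=\kappa N^2/|\Omega|+O(N^{3/2})$. All but $O(\sqrt N)$ components are $(R,\eta)$-crystalline at density $N/|\Omega|$.
\item[\rm(ii)] Let $V$ be continuous with $V(x)\to\infty$ as $|x|\to\infty$, and let $u$ minimize $E^V(u):=E(u)+N\sum_i\int Vu_i^2$. Set $\rho_V:=(\nu-V)_+/(2\kappa)$, where $\nu$ is chosen so that $\int\rho_V=1$. Then
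\[
\frac{E^V(u)}{N^2}\to e_V:=\int(\kappa\rho_V^2+V\rho_V),\qquad \frac1N\sum_iu_i^2\rightharpoonup\rho_V\ \text{ as measures}.
\]
All but $o(N)$ components are $(R,\eta)$-crystalline, at densities that may depend on the component.
\end{itemize}
\end{thm}

For $V=|x|^p$, a dilation by $N^{1/(p+2)}$ removes the factor $N$ in front of $V$. Part (ii) therefore describes the ground states of \eqref{sys} in the fixed traps of \cite{GZZ}, whose energy is $(e_V+o(1))N^{(2p+2)/(p+2)}$.

To our knowledge, no crystallization theorem was previously known for \eqref{sys}. Planar crystallization has been proved for sticky disks \cite{HR}, for pair potentials with a narrow well \cite{T}, and for a particle model of copolymers \cite{BPT}. Recent preprints treat completely monotone pair potentials \cite{O} and the Wigner crystal \cite{MS}. The honeycomb asymptotics for Cheeger clusters is proved in \cite{BF}. These results do not apply here. Our unknowns are functions which overlap, deform and choose their own widths, and which need not be localized at all. Moreover, an asymptotic expansion of the energy cannot yield Theorem \ref{thm1}: an error of $o(1)$ per component would still allow a positive density of defects.

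The proof combines three ingredients.
\begin{itemize}
\item The spikes almost form a \emph{Minkowski arrangement}, that is, a family of unequal disks none of which contains the center of another. Fejes T\'oth \cite{FT} proved that the densest such arrangement is hexagonal; see also \cite{KL}. We prove a local and stable version of his bound, using the enlarged disks from Rogers' proof of Thue's theorem as presented in \cite{H}.
\item Away from defects, we expand each component around a moved copy of the exact profile $U$, rather than around $q$. The resulting lower bound has no error on the crystal.
\item The terms that are linear in the strain cancel, at all ranges, against the pressure term in \eqref{stab}.
\end{itemize}
The general scheme of charging errors to defects and resumming long-range interactions is due to Theil \cite{T}.

Section 2 constructs $U$. Theorems \ref{thm1} and \ref{thm2} are proved in Section 3, and Theorem \ref{thm3} in Section 4. The appendix contains the proofs of an interaction estimate (Lemma A) and of the geometric inequality (Lemma B).

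\section{Existence of the Lattice Profile}

In Sections 2, 3 and 5, $\beta$ is fixed and $\delta$ is small. Positive constants $c,C$ depend only on $\beta$, the symbol $o(1)$ refers to $\delta\to0$, and $f\asymp g$ means $cg\le f\le Cg$.

The function $q$ decays exponentially \cite{GNN}. By variation of constants, $q$ and $q'$ agree at infinity with a multiple of the Bessel function $K_0$ and its derivative, up to exponentially small relative errors. Together with the equation for $q$, this gives, for $r=|x|$ and $k\le2$,
\begin{equation}\label{q}
\begin{gathered}
q\asymp(1+r)^{-1/2}e^{-r},\qquad |\nabla^kq|\le Cq,\\
r(\ln q)'=-r+O(1),\qquad r^2(\ln q)''=O(1).
\end{gathered}
\end{equation}
In particular $q(x+y)\le Cq(x)e^{1.1|y|}$.

Let $L:=-\Delta+1-3Q^2$ and $\mathcal O:=\{\psi\in H^1:\psi\perp x_1q,\ x_2q,\ |x|^2q\text{ in }L^2\}$. We recall the following standard facts \cite{K,W2,W3}.

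\begin{lem}\label{mod}
{\rm(i)} For $\psi\in\mathcal O$, we have $\langle L\psi,\psi\rangle\ge c\|\psi\|_{H^1}^2-C\langle\psi,q\rangle^2$.

{\rm(ii)} If $w\ge0$, $\|w\|_2=1$ and $\E_{a^*}(w)/\|\nabla w\|_2^2$ is small enough, then
\[
w=\lam\,(q+\psi)\big(\lam(\cdot-x)\big),\qquad \psi\in\mathcal O,\qquad \|\psi\|_{H^1}^2\le C\,\E_{a^*}(w)/\|\nabla w\|_2^2 .
\]
The center $x$ and the scale $\lam$ are unique among the decompositions with $\psi\in\mathcal O$ small in $H^1$.
\end{lem}

Part (ii) comes from the compactness of optimizing sequences for the Gagliardo--Nirenberg inequality and the implicit function theorem. The bound on $\psi$ follows from (i), because $\|q+\psi\|_2=1$ implies $\langle\psi,q\rangle=-\frac12\|\psi\|_2^2$ and $\E_{a^*}(q+\psi)=\langle L\psi,\psi\rangle+O(\|\psi\|_{H^1}^3)$.

For a profile $U$ and a spacing $D$ we write
\[
W:=\sum_{v\in\Lambda\setminus0}U_v^2,\qquad \Psi(s):=\frac\beta2\sum_{v\in\Lambda\setminus0}\int U^2\,U(\cdot-sv)^2,\qquad h:=\E_a(U)+\Psi(D),
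\]
\[
\zeta:=q(D),\qquad \eps:=\int q^2\,q(\cdot-D)^2,\qquad \tau:=(\ln D)^2 .
\]
Thus $h$ is the energy per component of the crystal $(U_v)$.

\begin{lem}\label{prof}
For small $\delta$ there are $D$, $\mu$ and $U>0$, with $D\to\infty$, $\mu\to1$, $\|U\|_2=1$, $U(\omega x)=U(x)$ and $U-q\in\mathcal O$, such that
\begin{gather}
-\Delta U+\mu U-aU^3+\beta WU=0,\label{EL}\\
D\Psi'(D)=-2h,\label{vir}\\
|\nabla^kU|\le Ce^{-0.9|x|}\ \ (k\le2),\qquad \|U-q\|_{H^4}\le C\zeta.\label{dec}
\end{gather}
\end{lem}

\noindent{\bf Proof.} \emph{Step 1: Existence.} Let $F_0$ be the infimum of
\[
F(w):=\E_a(w)+\frac\beta2\sum_{v\in\Lambda\setminus0}\int w^2w(\cdot-v)^2
\]
over $w\in H^1$ with $w(\omega x)=w(x)$ and $\|w\|_2=1$. Sobolev's inequality on each cell shows that $F$ is smooth on $H^1$. The trial function $\lam q(\lam x)$ with $\lam=|\ln\delta|$ gives $F_0\le C\delta(\ln\delta)^2=o(1)$.

Let $w\ge0$ be admissible, with $F(w)\le F_0+\delta$. The Cauchy--Schwarz inequality for $\sum_vw(\cdot-v)^2$ on one cell gives $\int w^4+\frac2\beta F(w)\ge2/\sqrt3$. Hence $\|\nabla w\|_2\ge c$, while $\E_{a^*}(w)=o(1)$. So Lemma \ref{mod} applies, with $\|\psi\|_{H^1}=o(1)$ and $\lam\ge c$. The center is $0$ by uniqueness and symmetry. Also $\lam\to\infty$ as $\delta\to0$, since otherwise $\int w^2w(\cdot-1)^2$ would not tend to $0$.

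Now fix $\delta$. A nonnegative minimizing sequence is bounded in $H^1$ by \eqref{GN}. By the preceding paragraph, a weak limit $w$ satisfies $m:=\|w\|_2^2\in(0,1]$ and $K:=\|\nabla w\|_2^2\ge c$. The Brezis--Lieb lemma, \eqref{GN} for the remainder, and Fatou's lemma give $F(w)\le F_0$. Therefore
\[
F_0\le F(w/\sqrt m)=m^{-2}\big(F(w)-(1-m)K\big)\le m^{-2}\big(F_0-(1-m)K\big).
\]
If $m<1$, this forces $K\le2F_0$, which is false. So $w$ is a minimizer.

Let $D$ be the scale of $w$, and set $U(x):=D^{-1}w(x/D)$. Then $U\to q$ in $H^1$. Equation \eqref{EL} holds by symmetric criticality, and $U>0$ by the maximum principle. Testing \eqref{EL} with $U$ gives $\mu\to1$. Finally, $\lam\mapsto\lam^2(\E_a(U)+\Psi(\lam D))$ is minimal at $\lam=1$, which is \eqref{vir}.

\medskip
\noindent\emph{Step 2: Estimates.} Since $D\ge1$, $W$ is bounded in $L^4$ on unit disks by $C\|U\|_{H^1}^2$, and $\|W\|_{C^k}\le C_k\|U\|_{H^{k+2}}^2$. By bootstrapping, $U$ is bounded in every $H^k$, so $U\to q$ uniformly. We have $-\Delta U+\mu U\le aU^3$, and the comparison principle gives $U\le Ce^{-0.9|x|}$. Interior estimates give the same bound for the derivatives.

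It follows that $\Psi(D)+|\Psi'(D)|\le Ce^{-1.7D}$ and $\|Wq\|_{H^2}\le C\zeta$. By \eqref{GN} and \eqref{vir}, $\delta\le Ch\le CDe^{-1.7D}\le\zeta$. The function $\psi:=U-q$ solves
\[
L\psi+\beta W\psi=(1-\mu)U-\delta a^*U^3-\beta Wq+a^*(3q\psi^2+\psi^3).
\]
Test with $\psi$, and use $W\ge0$, Lemma \ref{mod}(i) and $\langle U,\psi\rangle=-\langle q,\psi\rangle=\frac12\|\psi\|_2^2$. This gives $\|\psi\|_{H^1}\le C\zeta$. Testing \eqref{EL} with $U$ then gives $|\mu-1|\le C\zeta$, and elliptic regularity yields $\|\psi\|_{H^4}\le C\zeta$. \qed

\medskip
The relative position of two neighboring spikes will be described by two stretches and two angles. For $X=(t,t',\vt,\vt')\in\R^4$, put
\[
H_X(z):=(D+t)e^{\ii\vt/D}+\frac{D+t}{D+t'}\,e^{\ii(\vt-\vt')/D}z,\qquad M(X):=e^{2\max(0,-t,-t')} .
\]
For a similarity $g$ let $I(g):=\int U^2(U^g)^2$, and set $\Phi(X):=I(H_X)$ and $X_0:=(1,1,0,0)$.

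\medskip
\noindent{\bf Lemma A.} {\em We have $\eps\asymp D^{-1/2}e^{-2D}$, so that $\zeta^2\asymp\eps D^{-1/2}$. Moreover,
\begin{gather*}
\Phi(0)+|\Phi'(0)|\le C\eps,\qquad -\Phi'(0)X_0\asymp\eps,\\
|\partial_\vt\Phi(0)|+|\partial_{\vt'}\Phi(0)|+\|(U^{H_0})^2U\|_2^2\le C\zeta^2 .
\end{gather*}
For $|X|\le C\tau$, with $M=M(X)$,
\begin{gather}
\Phi(X)\ge\Phi(0)+\Phi'(0)X+c\eps\tau^{-3}M(t^2+t'^2)-C\zeta^2M|X|^2,\label{A1}\\
\big\|\big((U^{H_X})^2-(U^{H_0})^2\big)U\big\|_2^2\le C\zeta^2M|X|^2.\label{A2}
\end{gather}}

By \eqref{dec}, the vectors with $|v|\ge\sqrt3$ contribute $O(e^{-3D})$ to $\Psi(D)$ and $\Psi'(D)$. Hence $\Psi(D)\le C\eps$ and $-\Psi'(D)\asymp\eps$. Since $\E_{a^*}(U)=O(\zeta^2)$, we obtain from \eqref{vir} and \eqref{GN} that
\begin{equation}\label{h}
h\asymp D\eps\asymp D^{1/2}e^{-2D},\qquad h=\delta\big(1+O(D^{-1})\big).
\end{equation}
Define $A:=\frac{\sqrt3}2D^2$ and $\kappa:=hA$. Then \eqref{asym} holds, and by scaling every crystal gives equality in \eqref{main}.

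\section{Crystallization: Case of $V=0$}

By scaling, it suffices to consider $\rho=1/A$ in Theorem \ref{thm2}. With $P:=h/A$ we then have
\[
\G=E(u)+P|\Sigma|-2hN .
\]
We may assume $|\Sigma|<\infty$. Outer sums over components or bonds are taken modulo $\Gamma$.

\subsection{Concentration and separation}

First delete all components with $E_i>3h$, and let $N_0$ be their number. The remaining $E_i$ can only decrease, so $\G$ decreases by at least $hN_0$. The remaining components satisfy
\begin{equation}\label{3h}
\E_a(u_i)\le3h,\qquad \sum_{j\ne i}\int u_i^2u_j^2\le Ch .
\end{equation}
Call $u_i$ \emph{diffuse} if $\|\nabla u_i\|_2<D^{-2}$, and let $N_1$ be the number of diffuse components. The other indices are called \emph{sites}. By \eqref{GN}, \eqref{h} and Lemma \ref{mod}, each site has a center $x_i$, a scale $\lam_i\in[\frac12D^{-2},2]$, and a remainder with $\|\psi_i\|_{H^1}^2\le ChD^4$. In particular,
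\begin{equation}\label{single}
\E_a(u_i)\ge h\lam_i^2(1-C/D).
\end{equation}
For distinct sites, put
\[
d_{ij}:=|x_i-x_j|,\qquad t_{ij}:=\lam_id_{ij}-D .
\]

\begin{lem}\label{sep}
{\rm(i)} For all distinct sites, $t_{ij}\ge-6\ln D$. In particular $d_{ij}\ge D/3$.

{\rm(ii)} There is a $\Gamma$-invariant set $Z\subset\Sigma$, disjoint from all the disks $B_{2D}(x_j)$, with $P|Z|\ge3hN_1$.
\end{lem}

\noindent{\bf Proof.} (i) Let $q_j:=\lam_jq(\lam_j(\cdot-x_j))$, so that $\|u_j-q_j\|_2^2\le ChD^4$. By Chebyshev's inequality, the set
\[
F_j:=\{y\in B_1(x_j):u_j(y)\ge\tfrac12q(2)\lam_j\}
\]
has area at least $\pi-ChD^8\ge3$. By \eqref{3h}, every remaining component $u_i$ satisfies
\begin{equation}\label{Fj}
\sum_{j\ne i}\int_{F_j}u_i^2\le ChD^4 .
\end{equation}
If $i$ is a site, it follows that $\int_{F_j}q_i^2\le ChD^4$. Hence $q(\lam_id_{ij}+2)^2\le ChD^8\le CD^9e^{-2D}$, and (i) follows from \eqref{q}.

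(ii) Let $u_i$ be diffuse. The Poincar\'e inequality gives
\[
\int_{B_{2D}(x_j)}u_i^2\le CD^3\Big(\int_{B_{2D}(x_j)}|\nabla u_i|^2+\int_{F_j}u_i^2\Big).
\]
By (i), these disks have bounded overlap. Using \eqref{Fj}, the mass of $u_i$ in their union is at most $CD^3(D^{-4}+hD^4)\le\frac12$.

Let $n$ be the sum of $u_i^2$ over all diffuse components, and let $Z:=\{n>0\}\setminus\bigcup_jB_{2D}(x_j)$. Then $\int_{Z/\Gamma}n\ge N_1/2$. By \eqref{3h} and $\int u_i^4\le CD^{-4}$, we also have $\int_{\R^2/\Gamma}n^2\le CD^{-4}N_1$. The Cauchy--Schwarz inequality gives $|Z|\ge cD^4N_1$, so $P|Z|\ge cD^2hN_1\ge3hN_1$. \qed

\medskip
Two sites are \emph{neighbors} if $t_{ij}\le\tau$ and $t_{ji}\le\tau$. In that case $\lam_j/\lam_i=1+O(\tau/D)$. By Lemma \ref{sep}(i), two neighbors of $i$ subtend an angle of at least $\pi/3-C\tau/D$ at $x_i$. So every site has at most six neighbors.

A site is \emph{regular} if it has six neighbors and $\lam_i\in[\frac34,\frac43]$. Otherwise it is a \emph{defect}. Let $\Reg$ be the set of regular sites and $N_2$ the number of defects. At a regular site, consecutive neighbors subtend angles $\pi/3+O(\tau/D)$. Furthermore,
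\begin{equation}\label{gap}
\lam_id_{ik}\ge1.7D\qquad\text{if $i\in\Reg$ and $k\neq i$ is not a neighbor of $i$.}
\end{equation}
Indeed, suppose $s:=\lam_id_{ik}/D<1.7$, and note that $s\ge1-o(1)$. Some neighbor $j$ makes an angle of at most $\pi/6+o(1)$ with $k$. Lemma \ref{sep}(i) for the pair $(j,k)$ gives $1+s^2-\sqrt3s\ge1-o(1)$. Thus $s\ge\sqrt3-o(1)$, a contradiction.

We next assign an area to each site. Let $B_i$ be the open disk with center $x_i$ and radius
\[
r_i:=\frac D{\sqrt3}\min(\lam_i^{-1},2).
\]
These disks lie in $\Sigma\setminus Z$, because $u_i\not\equiv0$ on $B_1(x_i)$. By Lemma \ref{sep}(i),
\begin{equation}\label{mink}
d_{ij}\ge(1-\xi)\sqrt3\max(r_i,r_j),\qquad \xi:=6(\ln D)/D .
\end{equation}
Let $2\alpha_{ij}$ be the angle of the arc $\partial B_i\cap B_j$. Explicitly,
\begin{equation}\label{alpha}
\cos\alpha_{ij}=\min\Big(1,\frac{d_{ij}^2+r_i^2-r_j^2}{2d_{ij}r_i}\Big).
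\end{equation}
With $f(\alpha):=\alpha-\sin\alpha\cos\alpha$, we have $|B_i\cap B_j|=r_i^2f(\alpha_{ij})+r_j^2f(\alpha_{ji})$. Bonferroni's inequality therefore gives
\begin{equation}\label{area}
|\Sigma|\ge|Z|+\sum_iA_i,\qquad A_i:=r_i^2\Big(\pi-\sum_{j\ne i}f(\alpha_{ij})\Big).
\end{equation}

\noindent{\bf Lemma B.} {\em Suppose that \eqref{mink} holds with $\xi$ small, and that the ratio of any two radii is at most $4$. Then $A_i\ge\frac{3\sqrt3}2r_i^2(1-C\xi)$. If $A_i\le\frac{3\sqrt3}2r_i^2(1+\sigma)$ for a small $\sigma\ge\xi$, then there are six indices $j$ with $d_{ij}\le(1+C\sigma)\sqrt3\min(r_i,r_j)$.}

\subsection{Energy estimates}

\begin{lem}\label{defect}
Every defect satisfies $\E_a(u_i)+PA_i-2h\ge c\eps\tau$. Every regular site satisfies
\begin{equation}\label{Ai}
PA_i=\frac h{\lam_i^2}\Big(1+\sum_{j}\Big[\frac{t_{ij}+2t_{ji}}{9D}+O\Big(\frac{t_{ij}^2+t_{ji}^2}{D^2}\Big)\Big]\Big),
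\end{equation}
where $j$ runs over its six neighbors.
\end{lem}

\noindent{\bf Proof.} Note that $P\frac{3\sqrt3}2r_i^2=h\min(\lam_i^{-2},4)$. If $\lam_i\notin[\frac34,\frac43]$, then $\lam_i^2+\min(\lam_i^{-2},4)\ge2+c$, and the claim follows from \eqref{single} and Lemma B. At any other defect there are fewer than six neighbors. Lemma B, with $\sigma=c\tau/D$ and $c$ small, then gives $PA_i\ge h\lam_i^{-2}(1+c\tau/D)$. We conclude by \eqref{single} and $h/D\asymp\eps$.

Let $i$ be regular and let $k$ not be a neighbor. By \eqref{gap} and \eqref{mink},
\[
r_i+r_k\le\frac{d_{ik}}{\sqrt3}\Big(\frac1{1.7}+1+o(1)\Big)<d_{ik},
\]
so $\alpha_{ik}=0$. For a neighbor $j$ we have $\sqrt3\,r_i/d_{ij}=D/(D+t_{ij})$ and $\sqrt3\,r_j/d_{ij}=D/(D+t_{ji})$. Then \eqref{alpha} gives
\[
\alpha_{ij}=\frac\pi6-\frac{t_{ij}+2t_{ji}}{\sqrt3D}+O\Big(\frac{t_{ij}^2+t_{ji}^2}{D^2}\Big).
\]
Since $\pi-6f(\pi/6)=\frac{3\sqrt3}2$ and $f'(\pi/6)=\frac12$, this proves \eqref{Ai}. \qed

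\medskip
We now attach a copy of $U$ to each regular site $i$. For each of its six \emph{bonds} $b=(i,j)$, where $j$ is a neighbor, write
\[
x_j-x_i=d_{ij}\,e^{\ii(\theta_b+\vt_{ij}/D)} .
\]
Here consecutive angles $\theta_b$ differ by exactly $\pi/3$, and
\begin{equation}\label{mean}
\sum_j\vt_{ij}=0,\qquad |\vt_{ij}|\le C\tau .
\end{equation}
Define
\[
g_b(z):=x_i+e^{\ii\theta_b}z/\lam_i,\quad U_i:=U^{g_b},\quad W_i:=\sum_{v\ne0}(U_v^{g_b})^2,\quad \phi_i:=u_i-U_i .
\]
By the symmetry of $U$, the last three functions do not depend on $b$.

Let $\B$ be the set of oriented bonds with both ends regular. For $b=(i,j)\in\B$, put $\bar b:=(j,i)$, $X_b:=(t_{ij},t_{ji},\vt_{ij},\vt_{ji})$ and $M_b:=M(X_b)$. A direct computation gives
\begin{equation}\label{trans}
g_{\bar b}(z)=g_bH_{X_b}(-z),\qquad\text{and hence}\qquad U_j=U^{g_bH_{X_b}} .
\end{equation}

The stretches control the angles. With $T:=\sum_{b\in\B}M_b(t_{ij}^2+t_{ji}^2)$, we claim that
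\begin{equation}\label{rigid}
\sum_{b\in\B}M_b|X_b|^2\le C\tau^2(T+N_2).
\end{equation}
Suppose that $i$ and all its neighbors are regular. Two consecutive neighbors $j,k$ are then neighbors of each other, by \eqref{gap} at $j$. The shape of the triangle $x_ix_jx_k$ is determined by
\[
\frac{d_{ik}}{d_{ij}}=\frac{D+t_{ik}}{D+t_{ij}},\qquad \frac{d_{jk}}{d_{ij}}=\frac{D+t_{jk}}{D+t_{ji}} .
\]
Hence $|\vt_{ik}-\vt_{ij}|\le C(|t_{ij}|+|t_{ik}|+|t_{ji}|+|t_{jk}|)$. By \eqref{mean}, each $|\vt_{ij}|$ is bounded by a constant times the sum of the stretches in the hexagon around $i$. At most $6N_2$ regular sites have a defect as a neighbor, so $\sum_b|X_b|^2\le CT+C\tau^2N_2$. Finally, if $M_b>e^2$, then $t_{ij}^2+t_{ji}^2\ge1$, and so $|X_b|^2\le C\tau^2(t_{ij}^2+t_{ji}^2)$. This proves \eqref{rigid}.

The next lemma separates the remainders $\phi_i$ from the positions. Let
\[
Y_i:=\sum_{j\in\Reg\setminus\{i\}}U_j^2-W_i
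\]
be the difference between the actual and the ideal environment of $i$.

\begin{lem}\label{expand}
There are constants $c,C_1>0$ such that, with $\mathcal J_i(Y):=\frac\beta2\int U_i^2Y-C_1\|U_iY\|_2^2$,
\[
\sum_{i\in\Reg}\Big(\E_a(u_i)+\frac\beta2\sum_{j\in\Reg\setminus\{i\}}\int u_i^2u_j^2\Big)\ge\sum_{i\in\Reg}\Big(h\lam_i^2+c\|\phi_i\|_{H^1}^2+\frac\beta2\int U_i^2Y_i-\frac{C_1}2\|U_iY_i\|_2^2\Big).
\]
In particular, if $Y_i=Y_i'+Y_i''$, the last two terms are at least $\mathcal J_i(Y_i')+\mathcal J_i(Y_i'')$.
\end{lem}

\noindent{\bf Proof.} The space $\mathcal O$ is rotation invariant and contains $\psi_i$ and $U-q$. So the pullback of $\phi_i$ by $g_b$ lies in $\mathcal O$ and is $o(1)$ in $H^1$. The mass constraints give $2\int U_i\phi_i=-\int\phi_i^2$. By \eqref{EL},
\begin{align*}
\E_a(u_i)={}&\lam_i^2\E_a(U)-2\beta\int W_iU_i\phi_i\\
&+\int\big(|\nabla\phi_i|^2+\mu\lam_i^2\phi_i^2-3aU_i^2\phi_i^2\big)+O(\|\phi_i\|_{H^1}^3).
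\end{align*}
By Lemma \ref{mod}(i), the second line is at least $c\|\phi_i\|_{H^1}^2$.

For the interaction, expanding $(u_iu_j-U_iU_j)^2\ge0$ gives
\[
u_i^2u_j^2\ge U_i^2U_j^2+2U_j^2U_i\phi_i+2U_i^2U_j\phi_j-U_iU_j(\phi_i^2+\phi_j^2).
\]
By \eqref{dec} and $d_{ij}\ge D/3$, we have $\|U_i\sum_{j\ne i}U_j\|_\infty=o(1)$. After summation, the last term is therefore absorbed by $c\sum\|\phi_i\|_{H^1}^2$. The terms linear in $\phi_i$ add up to $2\beta\int Y_iU_i\phi_i$, to which we apply Young's inequality. It remains to note that $\lam_i^2\E_a(U)+\frac\beta2\int U_i^2W_i=h\lam_i^2$. \qed

\medskip
Let $Y_i'$ collect the terms of $Y_i$ that come from neighbors of $i$ and from the six vectors with $|v|=1$, and let $Y_i'':=Y_i-Y_i'$. Lemma A controls $Y_i'$. The part $Y_i''$ is much smaller, but an exact inequality requires us to identify its first-order term. To this end we follow lattice paths through the configuration.

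Let $\mathsf r:\B\to\B$ send a bond to the next bond of $\B$ with the same origin, counterclockwise. Both $\mathsf r$ and $b\mapsto\bar b$ are permutations of $\B$ that commute with $\Gamma$, \emph{whether or not there are defects}.

For $v\in\Lambda\setminus0$, fix a shortest representation $v=\omega^{k_1}+\dots+\omega^{k_n}$ and write $\|v\|:=n$. Then $\frac{\sqrt3}2n\le|v|\le n$. For $b\in\B$ define
\[
b_1:=\mathsf r^{k_1}b,\qquad b_{l+1}:=\mathsf r^{3+k_{l+1}-k_l}\,\overline{b_l},
\]
with exponents reduced to $\{0,\dots,5\}$. Let $j(b,v)$ be the endpoint of $b_n$, and let $\mathbf X_{b,v}:=(X_{b_1},\dots,X_{b_n})$. Each map $b\mapsto b_l$ is a permutation, so
\begin{equation}\label{perm}
\sum_{b\in\B}\mathbf X_{b,v}=(\bar X,\dots,\bar X),\qquad \bar X:=\sum_{b\in\B}X_b .
\end{equation}

Define the similarity
\[
G_v(X^1,\dots,X^n):=(\omega^{k_1}H_{X^1}\omega^{-k_1})\circ\dots\circ(\omega^{k_n}H_{X^n}\omega^{-k_n}),
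\]
and let $L_v$ be the differential of $I\circ G_v$ at $0$. Note that $G_v(tX_0,\dots,tX_0)$ is the translation by $(D+t)v$. If all neighbors of the origins of $b_1,\dots,b_n$ are regular, then $\mathsf r$ acts there as a rotation by $\pi/3$, and \eqref{trans} gives
\begin{equation}\label{chart}
U_{j(b,v)}=U^{g_bG_v(\mathbf X_{b,v})} .
\end{equation}

\begin{lem}\label{far}
We have
\begin{align*}
\sum_{i\in\Reg}\mathcal J_i(Y_i'')\ge{}&\frac\beta{12}\sum_{\|v\|\ge2}L_v(\bar X,\dots,\bar X)\\
&-Ce^{-3D}\Big(N_2+\sum_{b\in\B}|X_b|^2+\sum_{i\in\Reg}(\lam_i-1)^2\Big).
\end{align*}
\end{lem}

\noindent{\bf Proof.} Put $s_j:=1$ if $j$ is a defect. If $j$ is regular, let $s_j$ be the sum of $|X_b|^2$ over the bonds $b\in\B$ issuing from $j$. For $i\in\Reg$ and $n\ge2$, let $S_n(i)$ be the sum of $s_j$ over the sites with $|x_j-x_i|\le2nD$. Since the sites are $D/3$-separated,
\begin{equation}\label{Sn}
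\sum_{i\in\Reg}S_n(i)\le Cn^2\Big(N_2+\sum_{b\in\B}|X_b|^2\Big).
\end{equation}
Bonds are shorter than $1.4D$. Hence, for $b$ issuing from $i$ and $\|v\|=n$, each entry of $\mathbf X_{b,v}$ has size at most $S_n(i)^{1/2}$.

Let $n_i\in\{2,3,\dots,\infty\}$ be the first $n$ with $S_n(i)>n^{-4}$. Then
\begin{equation}\label{nonflat}
1\le n^4S_n(i)\qquad\text{for }n\ge n_i .
\end{equation}

\emph{Step 1: Bounds for $G_v$.} Write $G_v(z)=p+mz$, and suppose $\sum_l|X^l|\le1/n$. Write $H_{X^l}(z)=p_l+m_lz$. Then $m=\prod_lm_l$ and $p=\sum_l\omega^{k_l}p_l\prod_{l'<l}m_{l'}$, so
\begin{equation}\label{pm}
|m-1|\le C/(nD),\qquad |p-Dv|\le C .
\end{equation}
The first and second partial derivatives of $p$ and $m$ are $O(n)$. Since $|p|\ge\frac{\sqrt3}2nD-C$, it follows from \eqref{dec} that
\begin{equation}\label{Gv}
\max_{|\alpha|\le2}\big|\partial^\alpha(I\circ G_v)\big|+\max_{|\alpha|\le1}\big\|U\,\partial^\alpha(U^{G_v})^2\big\|_2^2\le Cn^2e^{-1.55nD}.
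\end{equation}
For any fixed power $k$, we have $n^ke^{-1.55nD}\le C_ke^{-3D-n}$ for all $n\ge2$.

\emph{Step 2: Matching sites with lattice points.} Suppose $n_i>2$, and fix a bond $b$ from $i$. If $2\le\|v\|=n<n_i$, there is no defect within distance $2nD$ of $x_i$, and $\sum_l|X_{b_l}|\le1/n$. So \eqref{chart} and \eqref{pm} apply, and the center of $j(b,v)$ is within distance $C$ of $g_b(Dv)$. These sites are therefore distinct, and none of them is $i$ or a neighbor of $i$. We call them, and the corresponding $v$, \emph{matched}. If $n_i=2$, nothing is matched.

Every unmatched site $k\ne i$ that is not a neighbor of $i$ satisfies
\begin{equation}\label{unm}
\lam_id_{ik}\ge\max(1.7,\ n_i/2)\,D .
\end{equation}
Indeed, in view of \eqref{gap}, suppose that $\lam_id_{ik}<n_iD/2$. The point $g_b^{-1}x_k$ lies within $D/\sqrt3$ of some $Dv$, and $\|v\|\le\frac2{\sqrt3}(\frac{n_i}2+\frac1{\sqrt3})<n_i$. The case $\|v\|\le1$ contradicts \eqref{gap}. In the other case, the site $j(b,v)$ has scale $\lam_i(1+o(1))$, and Lemma \ref{sep}(i) forces $k=j(b,v)$. This proves \eqref{unm}.

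\emph{Step 3: The estimate at one site.} We claim that
\begin{equation}\label{one}
\mathcal J_i(Y_i'')\ge\frac\beta{12}\sum_{b\in\B\text{ from }i}\ \sum_{\|v\|\ge2}L_v(\mathbf X_{b,v})-Ce^{-3D}\Big((\lam_i-1)^2+\sum_{n\ge2}e^{-n}S_n(i)\Big).
\end{equation}

Consider first $\int U_i^2Y_i''$. By \eqref{chart}, Taylor's formula and \eqref{Gv}, a matched $v$ with $\|v\|=n$ contributes
\[
\lam_i^2\big[I(G_v(\mathbf X_{b,v}))-I(G_v(0))\big]=\lam_i^2L_v(\mathbf X_{b,v})+O\big(n^4e^{-1.55nD}S_n(i)\big).
\]
Unmatched sites contribute positively. For an unmatched $v$, both $I(G_v(0))$ and $L_v(\mathbf X_{b,v})$ are $O(n^6e^{-1.55nD}S_n(i))$, by \eqref{Gv} and \eqref{nonflat}. Replacing the factor $\lam_i^2$ by $1$ costs at most $Cn^3e^{-1.55nD}((\lam_i-1)^2+S_n(i))$. There are $6n$ vectors with $\|v\|=n$. If $n_i>2$, all six bonds from $i$ are in $\B$, and we average over them. If $n_i=2$, all the linear terms are already bounded by the error term.

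Consider next $\|U_iY_i''\|_2$. By \eqref{Gv} and \eqref{nonflat}, each $v$ with $\|v\|=n$ contributes at most $Cn^3e^{-0.775nD}S_n(i)^{1/2}$, whether it is matched or not. By the Cauchy--Schwarz inequality, the square of their sum is bounded by the error term in \eqref{one}.

An unmatched regular site $k$ contributes $\|U_iU_k^2\|_2\le Ce^{-0.9\lam_id_{ik}}$, since $2\lam_k\ge\frac32>\frac43\ge\lam_i$. There are no such sites if $n_i=\infty$. Otherwise, by \eqref{unm}, the separation of the sites and \eqref{nonflat}, the square of their total contribution is at most
\[
Cn_i^2e^{-1.8\max(1.7,\,n_i/2)D}\le Ce^{-3D-n_i}S_{n_i}(i).
\]
This proves \eqref{one}. Summing over $i$ and using \eqref{perm} and \eqref{Sn} completes the proof. \qed

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\noindent\emph{Step 1: Collecting the estimates.} We drop the energies of the diffuse components and all interactions that involve a component outside $\Reg$. These terms are nonnegative. By \eqref{area} and Lemmas \ref{sep}(ii), \ref{defect} and \ref{expand},
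\begin{align*}
\G\ge{}&h(N_0+N_1)+c\eps\tau N_2\\
&+\sum_{i\in\Reg}\Big(h\lam_i^2+PA_i-2h+c\|\phi_i\|_{H^1}^2+\mathcal J_i(Y_i')+\mathcal J_i(Y_i'')\Big).
\end{align*}
The leading term of \eqref{Ai} combines with $h\lam_i^2-2h$ to give $h(\lam_i-\lam_i^{-1})^2$. The rest of $PA_i+\mathcal J_i(Y_i')$ is estimated bond by bond.

A bond from a regular site to a defect contributes at least $-C\eps\ln D$, by Lemma \ref{sep}(i), Lemma A and $h/D\asymp\eps$. There are at most $6N_2$ such bonds. As $\ln D=o(\tau)$, they are absorbed by $c\eps\tau N_2$.

By \eqref{trans}, \eqref{A1} and \eqref{A2}, a bond $b=(i,j)\in\B$ contributes at least
\[
\frac h{9D\lam_i^2}(t_{ij}+2t_{ji})+\frac\beta2\lam_i^2\,\Phi'(0)X_b+c\eps\tau^{-3}M_b(t_{ij}^2+t_{ji}^2)-C\eps D^{-1/2}M_b|X_b|^2 .
\]
Replacing $\lam_i$ by $1$ in the first two terms costs at most
\[
C\eps|\lam_i-1||X_b|\le\tfrac1{12}h(\lam_i-\lam_i^{-1})^2+C\eps D^{-1}|X_b|^2 .
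\]
Adding Lemma \ref{far} and using \eqref{rigid}, we arrive at
\begin{equation}\label{almost}
\begin{split}
\G\ge{}&h(N_0+N_1)+c\eps\tau N_2+c\sum_{i\in\Reg}\big(h(\lam_i-1)^2+\|\phi_i\|_{H^1}^2\big)\\
&+c\eps\tau^{-3}T-C\eps D^{-1/2}\tau^2(T+N_2)+\ell(\bar X),
\end{split}
\end{equation}
where $\ell$ is the linear form
\[
\ell(X):=\frac h{9D}(t+2t')+\frac\beta2\Phi'(0)X+\frac\beta{12}\sum_{\|v\|\ge2}L_v(X,\dots,X).
\]

\noindent\emph{Step 2: Cancellation of the linear term.} Since $\B$ is invariant under reversal, $\bar X$ has the form $(\bar t,\bar t,\bar\vt,\bar\vt)$. By \eqref{mean}, only regular sites adjacent to a defect contribute to $\bar\vt$, so $|\bar\vt|\le C\tau N_2$. The coefficients of $\vt$ and $\vt'$ in $\ell$ are $O(\zeta^2)$, by Lemma A and \eqref{Gv}.

The direction $X_0$ corresponds to a dilation of the lattice, so
\[
\Psi'(D)=3\beta\,\Phi'(0)X_0+\frac\beta2\sum_{\|v\|\ge2}L_v(X_0,\dots,X_0).
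\]
The identity \eqref{vir} now gives the exact cancellation
\[
\ell(X_0)=\frac h{3D}+\frac16\Psi'(D)=0 .
\]
Hence $|\ell(\bar X)|\le C\eps D^{-1/2}\tau N_2$.

Since $\tau^5D^{-1/2}\to0$, all the negative terms in \eqref{almost} are absorbed when $\delta$ is small. This fixes $a_0$. None of the smallness conditions has involved $N$ or $\Gamma$. Using \eqref{rigid} once more, we obtain a constant $c_a>0$, depending only on $a$ and $\beta$, such that
\begin{equation}\label{final}
\G\ge c_a\Big(N_0+N_1+N_2+\sum_{b\in\B}|X_b|^2+\sum_{i\in\Reg}\big((\lam_i-1)^2+\|\phi_i\|_{H^1}^2\big)\Big).
\end{equation}

\noindent\emph{Step 3: Conclusion.} Put $z_j:=1$ for a defect, and $z_j:=s_j+(\lam_j-1)^2+\|\phi_j\|_2^2$ for a regular site. Fix an integer $n\ge2R+2$. Suppose that the sum of $z_j$ over $|x_j-x_i|\le2nD$ is smaller than a sufficiently small $\eta'=\eta'(a,\beta,R,\eta)$. Then $i$ is regular and $n_i>n$. Moreover, $g_b$ is close to a rigid motion, and $G_v(\mathbf X_{b,v})$ is close to the translation by $Dv$ for $0<|v|\le R$. By \eqref{chart}, $u_i$ is $(R,\eta)$-crystalline at density $1/A$. By the separation of the sites, at most $Cn^2\sum_jz_j/\eta'$ sites fail this condition. Together with \eqref{final}, this proves Theorem \ref{thm2}.

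Now let $\Gamma$ be a lattice, scaled so that $|\R^2/\Gamma|=NA$, and take $\Sigma=\R^2$. Then $\G=E(u)-hN$, and \eqref{final} gives \eqref{main}. If equality holds, every component is a regular site with $\lam_i=1$ and $\phi_i=0$, and all $X_b$ vanish. Fix a site $i$ and a bond $b$ from it. Then $n_i=\infty$. By \eqref{chart} we have $u_{j(b,v)}=U_v^{g_b}$ for all $v\neq0$, and by \eqref{unm} there are no other components. So the configuration is a crystal. The remaining assertions of Theorem \ref{thm1} were proved in Section 2. \qed

\section{Crystallization: Case of a Confined System}

This section contains the proof of Theorem \ref{thm3}. Here $a$ is fixed, and constants may depend on $a,\beta,\Omega,V,R$ and $\eta$.

\medskip
\noindent{\bf Proof of Theorem \ref{thm3}(i).} Apply Theorem \ref{thm2} with $\rho=N/|\Omega|$. We can choose $\Sigma$ with $|\Sigma|\le|\Omega|+CN^{-1/2}$, which gives
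\begin{equation}\label{low}
E(u)\ge\kappa N^2/|\Omega|-CN^{3/2}+cN\,N_{R,\eta}.
\end{equation}

For the upper bound, take a crystal of density $\rho'=\rho(1+KN^{-1/2})$. If the constant $K$ is large, at least $N$ of its centers lie in $\Omega$ at a distance of at least one lattice spacing from $\partial\Omega$. Keep $N$ of these components. If the center of a component is between $n$ and $n+1$ spacings from $\partial\Omega$, cut it off smoothly at a radius of $n$ spacings and renormalize it. By \eqref{dec}, this raises the total energy by at most $CNe^{-cn}$. There are at most $Cn\sqrt N$ such components. Hence
\[
E(u)\le\kappa\rho'N+CN^{3/2}\le\kappa N^2/|\Omega|+CN^{3/2}.
\]
Comparing with \eqref{low} proves (i). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm3}(ii).} Adding a constant, we may assume $V\ge0$. The function $\rho_V$ is the unique minimizer of $\int(\kappa\rho^2+V\rho)$ among probability densities, and $e_V=\nu-\kappa\int\rho_V^2$.

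\medskip
\noindent\emph{Step 1: Upper bound.} Approximate $\rho_V$ by a step function on finitely many disjoint squares. Place the corresponding number of components in each square, and use part (i) there. This gives $E^V(u)\le N^2(e_V+o(1))$. By \eqref{GN}, it follows that $\sum_i\int u_i^4\le CN^2$.

\medskip
\noindent\emph{Step 2: Random localization.} From now on, $o(1)$ denotes a quantity that tends to $0$ as first $N\to\infty$ and then $l\to0$. Take a periodic partition of unity $\sum_k\chi_k^2=1$ on a square grid of side $l$, with $\sum_k|\nabla\chi_k|^2\le Cl^{-4}$. We require that $\chi_k$ be supported in a square $Q_k$ of side $l+l^2$, and equal to $1$ on the concentric square of side $l-l^2$. Averaging over translations of the grid, we can arrange that
\[
\sum_i\int\Big(1-\sum_k\chi_k^4\Big)u_i^4\le ClN^2 .
\]

Let $m_{ik}:=\int\chi_k^2u_i^2$. Independently for each $i$, choose $k(i)=k$ with probability $m_{ik}$. Set $m_i:=m_{i,k(i)}$ and $w_i:=m_i^{-1/2}\chi_{k(i)}u_i$. Then $\|w_i\|_2=1$ and $\mathbb E\,w_i^2=u_i^2$. So the potential energy is unchanged on average, and by independence so is the repulsion. By the IMS localization formula, the average kinetic energy increases by at most $Cl^{-4}N$. Finally, $\mathbb E\,[m_i\int w_i^4]=\sum_k\int\chi_k^4u_i^4$. Therefore
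\begin{equation}\label{rand}
\mathbb E\Big[E^V(w)+\frac a2\sum_i(1-m_i)\int w_i^4\Big]\le E^V(u)+o(1)N^2 .
\end{equation}

Let $\rho_k:=\max_{Q_k}\rho_V$, so that $V\ge\nu-2\kappa\rho_k$ on $Q_k$. If $\rho_k>0$, let $\G_k\ge0$ be the quantity \eqref{stab} for the family $\{w_i:k(i)=k\}$ at density $N\rho_k$. Here $\Sigma=\Sigma_k$ is the $2(N\rho_k)^{-1/2}$-neighborhood of $Q_k$. If $\rho_k=0$, let $\G_k:=0$. Dropping the interactions between different families, we get
\[
E^V(w)\ge\sum_k\G_k+N^2\Big(\nu-\kappa\sum_{\rho_k>0}\rho_k^2|\Sigma_k|\Big)=\sum_k\G_k+N^2(e_V+o(1)).
\]
Together with \eqref{rand} and Step 1, this proves $N^{-2}E^V(u)\to e_V$ and
\begin{equation}\label{small}
\mathbb E\Big[\sum_k\G_k+\sum_i(1-m_i)\int w_i^4\Big]=o(1)N^2 .
\end{equation}

The convergence of the energy also holds for $V+s\varphi$, with $\varphi\in C_c(\R^2)$. Using $u$ as a trial state for that problem gives
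\[
e_{V+s\varphi}-e_V\le\liminf_{N\to\infty}\ \frac sN\sum_i\int\varphi u_i^2 .
\]
The left side equals $s\int\varphi\rho_V+o(s)$ as $s\to0$. Taking $s$ of both signs, we conclude that $N^{-1}\sum_iu_i^2\rightharpoonup\rho_V$. No mass is lost, since the limit is a probability measure.

\medskip
\noindent\emph{Step 3: Local structure.} Fix $\gamma>0$. By the convergence of the density, the expected number of indices $i$ with $\rho_{k(i)}<\gamma$ is at most $(C\gamma+o(1))N$. We consider only the other indices.

By \eqref{small} and Theorem \ref{thm2}, all but $o(1)N$ of them, on average, are such that $w_i$ is $(0,\frac12)$-crystalline at density $N\rho_{k(i)}$. Such a $w_i$ has mass at least $1/16$ in a disk of area $C/(\gamma N)$, so $\int w_i^4\ge c\gamma N$. Moreover $\|u_i-w_i\|_2^2\le2(1-m_i)$. By \eqref{small}, the expected number of indices under consideration with $\|u_i-w_i\|_2\ge\eta/2$ is thus $o(1)N$.

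Delete these indices from their families. Each deletion increases $\G_k$ by at most $2\kappa N\rho_k\le CN$, so the expectation of $\sum_k\G_k$ remains $o(1)N^2$. By Theorem \ref{thm2}, all but $o(1)N$ of the remaining $w_i$, on average, are $(R,\eta/2)$-crystalline within the reduced families. For each such $i$, the component $u_i$ is $(R,\eta)$-crystalline in the original configuration. Hence at most $(C\gamma+o(1))N$ components of $u$ are not crystalline. Letting $\gamma\to0$ finishes the proof. \qed

\section{Appendix: Some Proofs}

\noindent{\bf Proof of Lemma A.} \emph{Step 1: The size of $\eps$.} By \eqref{q} and elliptic coordinates,
\[
\eps\le C\int\frac{e^{-2|y|-2|y-D|}}{|y|\,|y-D|}\,dy=2\pi CK_0(2D)\le CD^{-1/2}e^{-2D}.
\]
Integration over $\{D/3\le y_1\le2D/3,\ |y_2|\le\sqrt D\}$ gives the matching lower bound.

\medskip
\noindent\emph{Step 2: Replacing $U$ by $q$.} Let $J(t,t'):=\int q^2(q^{H_X})^2$, which does not depend on $\vt,\vt'$. Put $\chi:=U^2-q^2$. By \eqref{q} and \eqref{dec}, $|\nabla^k\chi|\le C(\zeta q+\zeta^2)$ for $k\le2$. Writing $H_X(z)=p+mz$, we have
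\[
\Phi-J=\int\chi\,(U^{H_X})^2+|m|^{-2}\int q^2\,\chi\circ H_X^{-1}.
\]
Here $|p|=D+t$, $|p|/|m|=D+t'$ and $m=1+o(1)$. The first and second derivatives of $p$ and $m$ are bounded. For $|\alpha|\le2$, it follows that
\begin{align*}
|\partial_X^\alpha(U^{H_X})^2(y)|&\le Ce^{-1.7|y-p|},\\
\big|\partial_X^\alpha\big(|m|^{-2}\chi(H_X^{-1}y)\big)\big|&\le C\big(1+|y-p|/D\big)^2\big(\zeta q(H_X^{-1}y)+\zeta^2\big).
\end{align*}
For the second bound we used that the derivatives of $m$ are in fact $O(1/D)$. Also $1+|y-p|/D\le C(1+|y|)$.

By \eqref{q}, we have $q(y)\le C\zeta\sqrt Me^{1.1|y-p|}$ and $q(H_X^{-1}y)\le C\zeta\sqrt Me^{1.2|y|}$. Hence
\begin{equation}\label{rem}
|\partial_X^\alpha(\Phi-J)|\le C\zeta^2\sqrt M,\qquad \|U\,\partial_X^\alpha(U^{H_X})^2\|_2\le C\zeta\sqrt M\qquad(|\alpha|\le2),
\end{equation}
where $U\le q+C\zeta$ was used for the second bound. Since $M(sX)\le M(X)$ for $0\le s\le1$, this gives \eqref{A2} and the two bounds by $C\zeta^2$ in the statement. It also reduces the other claims to $J$.

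\medskip
\noindent\emph{Step 3: Convexity of $J$.} With $s=1+t/D$, $s'=1+t'/D$ and $\mathbf t=(t,t')$, a change of variables gives
\[
J=s'^2\int q(s|y|)^2\,q(s'|y-D|)^2\,dy .
\]
Let $d\pi:=\eps^{-1}q(y)^2q(y-D)^2dy$, a probability measure. We expand the logarithm of the integrand by \eqref{q}, and obtain
\[
J=\eps\int e^{Y+O(|\mathbf t|^2/D^2)}d\pi,\qquad Y(y)=-\frac{2t|y|+2t'|y-D|}D+O\Big(\frac{|\mathbf t|}D\Big).
\]
Here $Y$ is exactly linear in $\mathbf t$, and both errors are uniform in $y$. Thus $J'(0)\mathbf t=\eps\int Yd\pi$. We have $\int(|y|+|y-D|)\,d\pi\asymp D$, because the contribution of $|y|>3D$ is exponentially small. With \eqref{rem}, this proves the assertions on $\Phi(0)$ and $\Phi'(0)$.

Put $\varphi(z):=e^z-1-z\ge0$. Since $|\int Yd\pi|\le C\tau$, we get
\begin{equation}\label{J}
J\ge J(0)+J'(0)\mathbf t+\frac\eps2\int\varphi(Y)\,d\pi-C\eps\tau D^{-2}|\mathbf t|^2 .
\end{equation}
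Consider the rectangle $\Pi:=\{D/\tau\le y_1\le2D/\tau,\ |y_2|\le\sqrt{D/\tau}\}$. On $\Pi$ we have $|y|+|y-D|\le D+C$, so \eqref{q} and Step 1 give $\pi(\Pi)=\pi(D-\Pi)\ge c\tau^{-1/2}$. Moreover,
\[
Y=-2t'+O(|\mathbf t|/\tau)\ \text{ on }\Pi,\qquad Y=-2t+O(|\mathbf t|/\tau)\ \text{ on }D-\Pi .
\]
On one of the two rectangles, $|Y|\asymp|\mathbf t|$. As $\varphi(z)\ge cz^2/(1+|z|)$, it follows that $\int\varphi(Y)d\pi\ge c\tau^{-3/2}|\mathbf t|^2$. If $M$ exceeds a large constant, then $\varphi(Y)\ge cM$ on one of the rectangles, and so $\int\varphi(Y)d\pi\ge c\tau^{-5/2}M|\mathbf t|^2$. In all cases,
\[
\int\varphi(Y)\,d\pi\ge c\tau^{-3}M|\mathbf t|^2 .
\]
Now \eqref{A1} follows from \eqref{J}, \eqref{rem} and Taylor's formula for $\Phi-J$. \qed

\medskip
\noindent{\bf Proof of Lemma B.} Replace every radius $r_j$ by $r_j^-:=(1-\xi)r_j$, and let $\alpha_{ij}^-$ be the new angles. The function $f$ is Lipschitz in $\cos\alpha$, and only boundedly many disks meet $B_i$. So \eqref{alpha} gives
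\[
\sum_jf(\alpha_{ij})=\sum_jf(\alpha_{ij}^-)+O(\xi).
\]
We now have $d_{ij}\ge\sqrt3\max(r_i^-,r_j^-)$, which has two consequences.

First, suppose the circles $i$ and $j$ meet, and let $\gamma$ be the angle subtended by $x_i,x_j$ at an intersection point. The law of cosines gives $\gamma\ge2\pi/3$. By the law of sines,
\begin{equation}\label{sine}
\sin\alpha_{ij}^-=\frac{r_j^-}{d_{ij}}\sin\gamma\le\frac1{\sqrt3}\cdot\frac{\sqrt3}2,\qquad\text{so}\qquad\alpha_{ij}^-\le\frac\pi6 .
\end{equation}

Second, no point $y$ of the circle $i$ lies in two other open disks. Otherwise two of the three centers would subtend an angle of at most $2\pi/3$ at $y$. Their distance would then be less than $\sqrt3$ times the larger of their radii. Hence the arcs are disjoint, and $\sum_j\alpha_{ij}^-\le\pi$.

Let $k:=f(\pi/6)/(\pi/6)$. Since $f$ is strictly convex on $[0,\pi/6]$ and $f(0)=0$, we have $k\alpha-f(\alpha)\ge c\min(\alpha,\pi/6-\alpha)$ there. Therefore
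\begin{align*}
\pi-\sum_jf(\alpha_{ij}^-)&=\frac{3\sqrt3}2+k\Big(\pi-\sum_j\alpha_{ij}^-\Big)+\sum_j\big(k\alpha_{ij}^--f(\alpha_{ij}^-)\big)\\
&\ge\frac{3\sqrt3}2+k\Big(\pi-\sum_j\alpha_{ij}^-\Big)+c\sum_j\min\Big(\alpha_{ij}^-,\frac\pi6-\alpha_{ij}^-\Big).
\end{align*}
This proves the first assertion.

Under the hypothesis of the second assertion, the last two terms are $O(\sigma)$. So exactly six of the angles are $\pi/6-O(\sigma)$. For each of these, \eqref{sine} gives $\sqrt3\,r_j^-/d_{ij}\ge1-C\sigma$ and $\gamma\le2\pi/3+C\sigma$. Then $\alpha_{ji}^-=\pi-\gamma-\alpha_{ij}^-\ge\pi/6-C\sigma$. Applying \eqref{sine} with $i$ and $j$ exchanged gives $\sqrt3\,r_i^-/d_{ij}\ge1-C\sigma$, which completes the proof. \qed

\end{document}
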